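\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title{Necessary and sufficient conditions for robustness of attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which sectional-hyperbolic attracting sets are robustly transitive. The criterion involves only the strong stable foliation and the singularities of the unperturbed flow. It holds in every dimension and for any number of singularities. It follows that, for a connected sectional-hyperbolic attracting set of a $C^r$ flow, $1\le r\le\infty$, robust transitivity, robust density of the closed orbits and robust chain recurrence are equivalent, and that each of them holds in the $C^r$ topology if and only if it holds in the $C^1$ topology. On $3$-manifolds, a singular-hyperbolic attractor is robust unless an unstable separatrix of a singularity converges to a closed orbit.
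\end{abstract}

\section{Introduction}

Hyperbolic attractors remain transitive under perturbation, whereas singular-hyperbolic ones need not \cite{MPu}. Morales and Pacifico \cite{MP} proved that a singular-hyperbolic attractor on a $3$-manifold does remain transitive if it has a single singularity and the closed orbits are dense for all nearby flows. They asked whether the converse holds, and they recorded Pujals' problem of finding conditions which involve the unperturbed flow alone. In this paper we give such a condition, and it is both necessary and sufficient. We place no restriction on the dimension or on the number of singularities, and we do not assume the unperturbed set to be transitive. The precise statements need some definitions.

Throughout, $X_t$ is the flow of a $C^r$ vector field $X$, $1\le r\le\infty$, on a closed manifold $M$. A {\em closed orbit} is a singularity or a periodic orbit. A compact invariant set is {\em transitive} if it is the $\omega$-limit set of one of its points. It is {\em chain transitive} if any two of its points are joined by pseudo-orbits inside the set with arbitrarily small jumps. It is {\em chain recurrent} if all its points are chain recurrent for the flow.

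An {\em attracting set} is a nonempty set $\Lambda=\cap_{t>0}X_t(U)$, where $U$ is a {\em block}, that is, a compact region along whose smooth boundary $X$ points inward. Blocks form a basis of neighborhoods of $\Lambda$. An {\em attractor} is a transitive attracting set. For $Y$ close to $X$ we put
$$\Lambda(Y)=\cap_{t>0}Y_t(U),\qquad \cB(Y)=\cup_{t>0}Y_{-t}(U),$$
and we call $\cB=\cB(X)$ the {\em basin} of $\Lambda$. Two blocks give the same $\Lambda(Y)$ when $Y$ is close enough to $X$, and $\Lambda(Y)$ is connected if $\Lambda$ is.

\begin{defi}[\cite{MP}]
An attracting set $\Lambda$ is {\em $C^r$ robust} if $\Lambda(Y)$ is transitive for all $Y$ in a $C^r$ neighborhood of $X$. It is {\em $C^r$ critically-robust} if the closed orbits are dense in $\Lambda(Y)$ for all $Y$ in such a neighborhood.
\end{defi}

\begin{defi}[\cite{MM}]
A compact invariant set $\Lambda$ is {\em sectional-hyperbolic} if its singularities are hyperbolic and it has a dominated splitting $T_\Lambda M=E^s\oplus E^c$, with $\dim E^s\ge1$ and $\dim E^c\ge2$, such that $DX_t$ contracts $E^s$ and expands the area of every $2$-plane in $E^c$, both at a uniform exponential rate.
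\end{defi}

For $\dim E^c=2$, in particular on $3$-manifolds, this is the singular-hyperbolicity of \cite{MPP}, except that we allow sets without singularities.

The basin of a sectional-hyperbolic attracting set is foliated by strong stable manifolds $W^{ss}(x)$ \cite{AM}. A set is {\em saturated} if it is a union of these leaves. A singularity $\sigma\in\Lambda$ is {\em Lorenz-like} if $W^{ss}(\sigma)$ has codimension one in $W^s(\sigma)$. In this case the two components $W^{s,+}(\sigma)$, $W^{s,-}(\sigma)$ of $W^s(\sigma)\setminus W^{ss}(\sigma)$ are called the {\em sides} of $\sigma$. Our criterion rests on the following notion.

\begin{defi}\label{barrier}
Let $\Lambda$ be a sectional-hyperbolic attracting set whose singularities are Lorenz-like. A {\em barrier} for $\Lambda$ is an invariant saturated set $F\subsetneq\cB$, closed in $\cB$, such that:
\begin{itemize}
\item[(B1)] every singularity in $F$ has at least one side contained in $F$;
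\item[(B2)] $F$ contains either the whole stable manifold of a singularity, or a chain transitive set which is not a singularity.
\end{itemize}
\end{defi}

\begin{maintheorem}\label{thA}
Let $\Lambda$ be a connected sectional-hyperbolic attracting set of a $C^r$ flow $X$, $1\le r\le\infty$, on a closed manifold of any dimension. The following are equivalent.
\begin{itemize}
\item[(a)] $\Lambda$ is $C^r$ robust.
\item[(b)] $\Lambda$ is $C^r$ critically-robust.
\item[(c)] $\Lambda(Y)$ is a homoclinic class for every $Y$ in a $C^1$ neighborhood of $X$.
\item[(d)] For every $C^\infty$ vector field $Z$ there are arbitrarily small $\eps>0$ for which $\Lambda(X+\eps Z)$ is chain recurrent.
\item[(e)] The singularities of $\Lambda$ are Lorenz-like and $\Lambda$ has no barrier.
\end{itemize}
\end{maintheorem}

The main theorem of \cite{MP} is the implication (b)$\Rightarrow$(a) for attractors with one singularity on $3$-manifolds. Condition (e) solves Pujals' problem for sectional-hyperbolic sets. For an attractor its first half is automatic (Lemma \ref{basic}), so {\em a sectional-hyperbolic attractor is robust if and only if it has no barrier}. By (c) and (d), if arbitrarily $C^1$ small perturbations can destroy transitivity, then a single smooth one-parameter perturbation destroys even chain recurrence.

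To see a barrier, consider a geometric Lorenz flow \cite{GW} whose quotient map is conjugate to $x\mapsto\sqrt2\,x-\mathrm{sign}(x)$ on $[-1,1]$. The points $\pm(\sqrt2-1)$ form a periodic orbit, and the only other points which ever reach it are $\pm1$. Take the stable manifold of the corresponding orbit of the flow, together with the side of the singularity which misses the attractor. The closure of this set is a barrier. When $\dim E^c=2$, barriers always come from connections of this kind.

\begin{maintheorem}\label{thB}
Let $\Lambda$ be a sectional-hyperbolic attractor with $\dim E^c=2$. Every barrier for $\Lambda$ contains
\begin{enumerate}
\item a periodic orbit, a cycle of connections between singularities, or the stable manifold of a singularity; and
\item an unstable separatrix of a singularity which converges to a closed orbit.
\end{enumerate}
In particular, a singular-hyperbolic attractor on a $3$-manifold is $C^1$ robust if no unstable separatrix of its singularities converges to a closed orbit.
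\end{maintheorem}

Let us compare with earlier work. Arroyo and Pujals \cite{AP} proved that singular-hyperbolic attractors on $3$-manifolds are homoclinic classes, which gives (a)$\Rightarrow$(b) in that dimension. They also consider a sufficient condition for robustness in terms of the attractor itself. In arbitrary dimension the closest result is due to Crovisier and Yang \cite{CY}: for flows in a $C^1$ open and dense set, sectional-hyperbolic Lyapunov stable chain recurrence classes are robust attractors. See \cite{RV} for generic classes which are not Lyapunov stable. These two works rely on $C^1$ generic properties and do not decide whether a given attractor is robust. Theorem \ref{thA} applies to every flow and uses no connecting lemma. Barros, Bonatti and Pacifico \cite{BBP} describe, in a family of three-dimensional examples, the bifurcations that occur when both sides of a singularity meet the attracting set. In higher dimensions there are also robust attractors whose central bundle expands volume but not all areas \cite{ABMR}; we do not treat those.

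Section 2 contains the estimates we need. Theorem \ref{thA} is proved in Section 3 and Theorem \ref{thB} in Section 4. The growth argument of Lemma \ref{growth} and the use of negative orbits in Theorem \ref{suff} are adapted from \cite{CY}. Proposition \ref{dense}(1) is in \cite{Ar}. The perturbation in Theorem \ref{nec} extends the pushing of a separatrix used in \cite{MP}.

\section{Sectional-hyperbolic attracting sets}

From now on $\Lambda$ is a connected sectional-hyperbolic attracting set of $X$. We write $Cl(A)$ for the closure of $A$ and $B(x,\rho)$ for closed balls.

We use the following standard facts on chain recurrence (see \cite{C} for the general theory). A connected chain recurrent attracting set is chain transitive. So is every $\alpha$-limit set. If $Y^n\to X$, a Hausdorff limit of chain transitive sets of $Y^n$ is chain transitive for $X$. Finally, a chain transitive set which strictly contains a hyperbolic singularity $\sigma$ contains regular orbits of both $W^s(\sigma)$ and $W^u(\sigma)$.

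We also use the stable manifold theorem in the following form (\cite{HPS}, \cite[Sections 3 and 4]{AM}). There are a block $U_0$ and a $C^1$ neighborhood $\cU$ of $X$ such that every $Y\in\cU$ has a continuous, invariant, uniformly contracted bundle $E^s_Y$ over $U_0$, with $E^s_X=E^s$ on $\Lambda$. This bundle is tangent to an invariant topological foliation with $C^1$ leaves $W^{ss}_Y(x)$, which the flow extends to $\cB(Y)$. The cone fields and graph transforms in the construction are uniform over $\cU$. Thus the local leaves have uniform size and contraction rate, and they depend continuously on $(x,Y)$ in the $C^1$ topology. The word {\em leaf} always refers to this foliation. The closure and the interior of a saturated set are saturated. We shall shrink $\cU$ several times without comment.

Let $\bar v$ denote the class of a vector $v$ in $TM/E^s_Y$. After shrinking $U_0$, there are $K,\lambda>0$ such that
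\begin{equation}\label{area}
|\overline{DY_tv}\wedge\overline{DY_tw}|\ge Ke^{\lambda t}|\bar v\wedge\bar w|
\qquad (Y\in\cU,\ x\in U_0,\ v,w\in T_xM,\ t\ge0).
\end{equation}
Indeed, for one large $t$ these areas are more than doubled by $DX_t$ over $\Lambda$. This is an open condition, and it can be iterated. By (\ref{area}), every periodic orbit $\gamma\subset U_0$ of $Y$ is hyperbolic, $W^s_Y(\gamma)$ is the union of the leaves through $\gamma$, and $W^u_Y(\gamma)$ is transverse and complementary to the leaves.

\begin{lemma}\label{basic}
$X(x)\in E^c_x$ for all $x\in\Lambda$. If $\Lambda$ is chain transitive, its singularities are Lorenz-like.
\end{lemma}

\begin{proof}
The $E^s$-component of $X$ is invariant and bounded. The negative flow expands $E^s$, so this component vanishes. As $X$ is tangent to $W^{ss}(\sigma)$, we get $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$ for every singularity $\sigma$. By area expansion $E^c_\sigma$ has at most one contracting eigenvalue. In particular $\sigma$ is not a sink, so $\Lambda\ne\{\sigma\}$. If $\Lambda$ is chain transitive it contains a regular orbit of $W^s(\sigma)$, whence $W^s(\sigma)\ne W^{ss}(\sigma)$.
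\end{proof}

{\em In the rest of this section the singularities of $\Lambda$ are assumed to be Lorenz-like.} Around each singularity $\sigma$ choose smooth coordinates $(\xi,z,u)$, with $z\in\R$, in which $DX(\sigma)=\mathrm{diag}(A_s,-a,A_u)$ and
$$\langle A_s\xi,\xi\rangle\le-a'|\xi|^2,\qquad \langle A_uu,u\rangle\ge b|u|^2,\qquad a'>a>0,\quad b>0.$$
Fix $\eta>0$, small in terms of these matrices. After a homothety, the boxes $\widehat Q_\sigma=\{|\xi|,|z|,|u|\le3\}$ are disjoint and interior to $U_0$, and on each of them:
\begin{itemize}
\item every $Y\in\cU$ is $\eta$-close to the linear field $DX(\sigma)$ in the $C^1$ norm;
\item $E^s_Y$ is $\eta$-close to the $\xi$-plane;
\item $|\xi|<\eta$ at the points of $\Lambda$.
\end{itemize}
The last property holds because $X\in E^c$ on $\Lambda$ and $E^c$ is almost the $(z,u)$-plane near $\sigma$. We take a Riemannian metric which is Euclidean in these boxes; this only changes constants.

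Let $Q_\sigma=\{|\xi|,|z|,|u|\le1\}$ and $Q=\cup_\sigma Q_\sigma$. Fix a block $U\subset \mathrm{int}\,U_0$ so small that $|\xi|<\eta$ on $U\cap Q$ and that $|\bar Y|\ge m>0$, for all $Y\in\cU$, on the compact set
$$N=U\setminus\mathrm{int}\,Q.$$
A {\em passage} is a maximal segment in some $Q_\sigma$ of an orbit in $U$. Orbits in $U$ enter $Q_\sigma$ transversally through $z=\pm1$ and exit transversally through $|u|=1$. Where $|u|\ge1/4$, the function $|u|$ increases at a speed bounded above and below.

The local unstable manifold $W^u_\loc(Y)$ of the singularity of $Y$ in $Q_\sigma$ is a graph $(\xi,z)=\psi_Y(u)$, $|u|<2$, with $\|\psi_Y\|_{C^1}=O(\eta)$. Put $\tilde w=(\tilde\xi,\tilde z)=(\xi,z)-\psi_Y(u)$. The derivative of $\tilde w$ along $Y$ vanishes where $\tilde w=0$, so the mean value theorem in $(\xi,z)$ gives
\begin{equation}\label{ode}
\dot{\tilde\xi}=A_s\tilde\xi+O(\eta|\tilde w|),\qquad
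\dot{\tilde z}=-a\tilde z+O(\eta|\tilde w|).
\end{equation}
Hence the cones $\{\pm\tilde z\ge2|\tilde\xi|\}$ are positively invariant in the box. Inside them $|\tilde z|$ decays at an exponential rate between $a/2$ and $2a$.

For a vector $e$ of the $\xi$-plane with $|e|\le\eta$ we define
\begin{itemize}
\item $D^\pm_e=\{\xi=e,\ z=\pm1,\ |u|<2\}$;
\item $p^\pm_e$, the point where $D^\pm_e$ meets the local stable manifold of the singularity;
\item $L^\pm_{Y,e}$, the union of the positive orbits of the points of $D^\pm_e$, followed as long as $|u|<2$;
\item $L_{Y,e}=L^+_{Y,e}\cup W^u_\loc(Y)\cup L^-_{Y,e}$;
\item $\iota^\pm_{Y,e}:L^\pm_{Y,e}\cup W^u_\loc(Y)\to D^\pm_e$, the map which sends each orbit segment of $L^\pm_{Y,e}$ to its initial point and $W^u_\loc(Y)$ to $p^\pm_e$.
\end{itemize}
We omit subscripts when no confusion can arise, and label the sides so that $p^\pm_e\in W^{s,\pm}(\sigma)$.

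\begin{lemma}\label{sheet}
$L$ is the graph of a $\frac1{10}$-Lipschitz function $\xi=\Gamma(z,u)$ on $[-1,1]\times\{|u|<2\}$, and $L^\pm=L\cap\{\pm\tilde z>0\}$. For every $\kappa>0$ there is $\beta>0$, independent of $Y$ and $e$, such that $\iota^\pm$ is $\kappa$-Lipschitz on $L\cap\{0\le\pm\tilde z\le\beta\}$.
\end{lemma}

\begin{proof}
Consider the immersion $(p,t)\mapsto Y_t(p)$, defined for $p\in D^+$ and $t>0$ as long as $|u|<2$. Its domain is connected. At $t=0$ its tangent planes have slope $O(\eta)$ over the $(z,u)$-plane. Since $a'>a$ and $\eta$ is small, the cone $|d\xi|\le\frac1{10}|(dz,du)|$ is positively invariant. Composing with the projection to $(z,u)$ we therefore obtain a local diffeomorphism into the simply connected set $\{|u|<2,\ \tilde z>0,\ z<1\}$. This map is proper: $z\to1$ when $t\to0$, $\tilde z\to0$ when $t\to\infty$, and $|u|\to2$ at the remaining boundary of the domain. So it is a covering, and hence a diffeomorphism.

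Thus $L^+$ is a graph of slope at most $\frac1{10}$, and so is $L^-$. Since $|\tilde\xi|\le|\tilde z|/2$ on both, they fit continuously along $W^u_\loc$, which projects onto the $C^1$ hypersurface $\tilde z=0$. This proves the first assertion.

Let $v$ be tangent to $L^+$ at $Y_t(p)$. Then $DY_{-t}v-D\iota^+(v)$ is a multiple of $Y(p)$. The vector $D\iota^+(v)$ lies in the $u$-plane, while the $z$-component of $Y(p)$ is close to $-a$. Applying (\ref{area}) to $DY_{-t}v$ and $Y(p)$ we get $|D\iota^+(v)|\le \mathrm{const}\cdot e^{-\lambda t}|v|$. Now $t\to\infty$ uniformly as $\tilde z\to0$, and $\{0<\tilde z\le\beta\}$ is convex in the coordinates $(\tilde z,u)$. This gives the Lipschitz bound on that set. It extends to $\tilde z=0$, because any limit of values of $\iota^+$ as $\tilde z\to0$ has its whole positive orbit in the box and so equals $p^+$. The proof for $\iota^-$ is the same.
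\end{proof}

In particular, a long passage enters near some $p^\pm_e$ and exits near $W^u_\loc$, uniformly in $Y$.

The leaves in the box are graphs of slope $O(\eta)$ over the $\xi$-plane. So, for $q$ in a fixed neighborhood of $W^u_\loc(X)\cap Q_\sigma$, the local leaf of $q$ meets $L$ in a single point $\pi(q)=\pi_{Y,e}(q)$. The map $\pi$ is continuous, and it moves $q$ along its leaf by at most $2d(q,L)$. Therefore
\begin{equation}\label{proj}
d(\pi(q),y)\le3\,d(q,y)\qquad\text{for all }y\in L.
\end{equation}
Near $\sigma$, the map $\pi$ sends $W^{s,\pm}(\sigma)$ into the orbit of $p^\pm$. It follows that {\em an invariant saturated set which meets a side contains that side}.

The next lemma deals with orbit segments of bounded length.

\begin{lemma}\label{regular}
There is $C\ge1$ with the following property. For each $T>0$ there are $\rho_T,C_T>0$ such that, if $Y$ is $C^1$ close enough to $X$, $x\in N$, $0\le t\le T$ and $x'=Y_t(x)$, then there is a continuous map $g:B(x',\rho_T)\to U_0$ satisfying:
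\begin{enumerate}
\item $d(g(q),x)\le Ce^{-\lambda t}d(q,x')$;
\item for some $s$ with $|s-t|<1$, the point $Y_s(g(q))$ lies in $W^{ss}_Y(q)$ at leaf distance at most $C_Td(q,x')$ from $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ range over the orthogonal complement of $E^s_Y(x)\oplus\R Y(x)$. The derivative at the origin of $(v,\tau)\mapsto Y_{t+\tau}(\exp_xv)$ is an isomorphism onto a complement of $E^s_Y(x')$, with bounds depending only on $T$. Hence the local leaf of a point $q$ near $x'$ cuts the image of this map in one point. Its parameters $(v,\tau)$ are continuous in $q$ and of order $d(q,x')$. We set $g(q)=\exp_xv$, and (2) follows.

If $\rho_T$ is small and $Y$ is close to $X$, the vector $\overline{DY_tv}+\tau\bar Y(x')$ differs from the class of $\exp_{x'}^{-1}q$ by at most $d(q,x')$. Taking the exterior product with $\bar Y(x')$ and using (\ref{area}), we obtain $Ke^{\lambda t}m|v|\le2\max|Y|\,d(q,x')$. This is (1), with $C$ independent of $T$.
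\end{proof}

We fix $T_0\ge2$ with $Ce^{-\lambda T_0}\le1/2$. Given $Y$, we say that a set $A$ {\em covers} a set $A'$ if there is a continuous map $g:A'\to A$ such that every $q\in A'$ satisfies $Y_t(g(q))\in W^{ss}_Y(q)$ for some $t\ge1$. This relation is transitive. If $A$ covers $A'$, every invariant saturated set meeting $A'$ also meets $A$.

\begin{lemma}\label{growth}
There is $\rho_0>0$ such that, for every $Y$ $C^1$ close to $X$, every nonempty open subset of $\cB(Y)$ covers a ball $B(x,\rho_0)$ with $x\in N$.
\end{lemma}

\begin{proof}
The stable manifolds of the singularities form a meager set, and every other orbit in $\cB(Y)$ visits $N$ at arbitrarily large times. So every open set covers a small ball centered in $N$. It remains to show that if $x\in N$ and $\rho\le\rho_0$, then $B(x,\rho)$ covers $B(x',2\rho)$ for some $x'\in N$.

Take $\beta$ from Lemma \ref{sheet} for $\kappa=1/(20C)$, then $T$ large, then $\rho_0$ small. If $Y_t(x)\in N$ for some $t\in[T_0,T]$, we conclude by Lemma \ref{regular}. Otherwise the orbit of $x$ begins, before time $T_0$, a passage of length at least $T-T_0$. Its entry point $y$ lies, say, in $D^+_e$, near $p^+_e$.

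Choose $y_1\in D^+_e$ with $d(y_1,y)=\rho/(2C)$ and $d(y_1,p^+_e)\ge\rho/(2C)$. Let $x'$ be the point where the orbit of $y_1$ exits $Q_\sigma$. It is close to $W^u_\loc$, so $x'\in N$ and $\tilde z(x')\le\beta/2$. On the other hand, Lemma \ref{sheet} gives $d(x',W^u_\loc)\ge\rho/(2C\kappa)=10\rho$. By (\ref{proj}), $\pi(B(x',2\rho))$ is a connected subset of $L\cap B(x',6\rho)$ containing $x'$. Hence it lies in $L^+\cap\{\tilde z\le\beta\}$. Thus $\iota^+\circ\pi$ maps $B(x',2\rho)$ into $B(y_1,6\kappa\rho)\subset B(y,\rho/C)$. Composing with the map of Lemma \ref{regular} for the segment from $x$ to $y$, we get the required covering.
\end{proof}

We write $\gamma_Y$ and $\sigma_Y$ for the continuations of closed orbits.

\begin{prop}\label{dense}
\begin{enumerate}
\item There are periodic orbits $\gamma_1,\dots,\gamma_l\subset\Lambda$ such that $\cup_iW^s(\gamma_i)$ is dense in $\cB$. Consequently every closed invariant saturated set $F\subsetneq\cB$ is disjoint from some $\gamma_i$.
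\item If $\gamma$ is a periodic orbit with $W^s(\gamma)$ dense in $\cB$, then $Cl(W^u_Y(\gamma_Y))$ is the homoclinic class of $\gamma_Y$ for every $Y$ $C^1$ close to $X$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We may assume $\bar X\neq0$ within distance $\rho_0$ of $N$. Take finitely many balls of radius $\rho_0/2$ whose centers form a $\rho_0/2$-dense subset of $N$. By Lemma \ref{growth} every open set covers one of them, and so does each of these balls. Hence every open set covers a ball of the family which covers itself. By Brouwer's theorem such a ball contains a point $q$ with $X_t(q)\in W^{ss}(q)$ for some $t\ge1$. The points $X_{nt}(q)$ converge in this leaf to a fixed point of $X_t$. It is not a singularity, because $\bar X(q)\ne0$. So the ball meets the stable manifold of a periodic orbit, and so does every set covering the ball. This gives the $\gamma_i$. If $F$ met all of them, it would contain their stable manifolds and would equal $\cB$.

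(2) A compact part of $W^s(\gamma)$ comes within $\rho_0/2$ of each point of $N$. So $W^s_Y(\gamma_Y)$ meets every ball $B(x,\rho_0)$, $x\in N$, and by Lemma \ref{growth} it is dense in $\cB(Y)$. It is also saturated, and the leaves through an open piece of $W^u_Y(\gamma_Y)$ fill an open set. Thus transverse homoclinic points are dense in $W^u_Y(\gamma_Y)$.
\end{proof}

We close with some notation for negative orbits. If $y\in N\cap\Lambda(Y)$, let $t$ be the first time $t\ge T_0$ with $Y_{-t}(y)\in N$, and put $y^-=Y_{-t}(y)$. Given $T>T_0$, we say that the step from $y$ is {\em short} if $t\le T$, and {\em long} otherwise, allowing $t=\infty$. In a long step the negative orbit of $y$ reaches, in time less than $T_0$, the exit point $y'$ of a passage of length at least $T-T_0$. Then either $y'\in W^u_\loc(Y)$ and $y^-$ is not defined, or $y'\in L^\pm_{Y,e}$ for some $e$ and $y^-=\iota^\pm_{Y,e}(y')$.

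\section{Proof of Theorem \ref{thA}}

Theorem \ref{thA} will follow from the two results below. In both of them the singularities of $\Lambda$ are assumed to be Lorenz-like.

\begin{thm}\label{suff}
If $\Lambda$ has no barrier, then $\Lambda(Y)$ is a homoclinic class for every $Y$ $C^1$ close to $X$.
\end{thm}

Given a barrier $F$, we call a singularity $\sigma$ {\em full} if both its sides lie in $F$. We call it {\em active} if it is not full and $F$ meets $W^u(\sigma)\setminus\{\sigma\}$. An active singularity belongs to $F$, so by (B1) exactly one of its sides lies in $F$.

\begin{thm}\label{nec}
If $\Lambda$ has a barrier $F$, there is a $C^\infty$ vector field $Z$ such that $\Lambda(X+\eps Z)$ fails to be chain transitive for every small $\eps>0$. If no singularity is active, one can take $Z=0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{suff}]
Let $\gamma$ be any periodic orbit in $\Lambda$ and put $H_Y=Cl(W^u_Y(\gamma_Y))\subset\Lambda(Y)$. We claim that $H_Y=\Lambda(Y)$ for all $Y$ $C^1$ close to $X$.

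Let $G$ be the set of points $x\in\cB$ for which there are a neighborhood $V$ of $x$ and a $C^1$ neighborhood $\cV$ of $X$ with the following property: the distance from $Y_t(y)$ to $H_Y$, measured along $W^{ss}_Y(Y_t(y))$, tends to $0$ as $t\to\infty$, uniformly in $y\in V$ and $Y\in\cV$.

The set $G$ is open. It contains $\gamma$, since $W^u(\gamma)$ is transverse to the leaves. It is invariant, since for fixed $s$ and $Y$ near $X$ the map $Y_{-s}$ sends a fixed neighborhood of $X_s(x)$ into $V$. It is also saturated. Indeed, let $x\in G$ and $x'\in W^{ss}(x)$. By invariance we may assume that the two points lie in one small local leaf. For $(y',Y)$ near $(x',X)$ the local $Y$-leaf of $y'$ then meets $V$, and so $x'\in G$.

Suppose that $W^{s,+}(\sigma)\subset G$, and take $V,\cV$ for the point $p^+_0$. By Lemma \ref{sheet} there is $\beta>0$ such that, for $Y$ near $X$, every point of $L_{Y,0}\cap\{0<\tilde z\le\beta\}$ has the form $Y_s(y)$ with $y\in V$ and $s\ge0$. Moreover $s\to\infty$ as $\tilde z\to0$. Letting $\tilde z\to0$ we obtain
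\begin{equation}\label{wu}
W^u_Y(\sigma_Y)\subset H_Y\qquad\text{for all $Y$ near $X$}.
\end{equation}
In addition, the convergence which defines $G$ is uniform on $L_{Y,0}\cap\{0\le\tilde z\le\beta\}$. The same applies to the other side. If both sides lie in $G$, the convergence is uniform on $L_{Y,0}\cap\{|\tilde z|\le\beta\}$. As $\pi_{Y,0}$ sends a fixed neighborhood of $\sigma$ into this set, we get $\sigma\in G$.

We have shown that $F=\cB\setminus G$ is a proper, closed, invariant, saturated subset of $\cB$ satisfying (B1). Since there is no barrier, (B2) fails. In particular every singularity has a side in $G$, and so satisfies (\ref{wu}).

Suppose now that there are $Y^n\to X$ and $y_n\in\Lambda(Y^n)\setminus H_{Y^n}$. By (\ref{wu}), the $\alpha$-limit set $A_n$ of $y_n$ is not a singularity for $n$ large. A subsequence of $A_n$ converges to a chain transitive set $A\subset\Lambda$ of $X$. This set is not a singularity either, because $\sigma_{Y^n}$ is the only orbit of $Y^n$ contained in $Q_\sigma$. As (B2) fails, $A$ contains a point $x\in G$. Take $V,\cV$ for $x$, with $V$ open, and fix $n$ such that $Y^n\in\cV$ and $A_n\cap V\neq\emptyset$. Then $y_n\in Y^n_t(V)$ for arbitrarily large $t$, which forces $y_n\in H_{Y^n}$. This contradiction proves the claim.

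By the claim and Proposition \ref{dense}(2), it remains to find a periodic orbit with dense stable manifold. By Proposition \ref{dense}(1), the closure $F_i$ in $\cB$ of some $W^s(\gamma_i)$ has nonempty interior. This interior is invariant and saturated, and it meets some $W^s(\gamma_j)$. So it contains $\gamma_j$, and then $W^u(\gamma_j)$. The claim, for $\gamma_j$ and $Y=X$, gives $\Lambda\subset F_i$. By Proposition \ref{dense}(1) again, $F_i=\cB$.
\end{proof}

We turn to Theorem \ref{nec}. Fix a barrier $F$ and put
$$h(y)=d(y,F),\qquad S_\sigma=W^u_\loc(X)\cap\{|u|=1\}.$$
Orient the $z$-axis of each active singularity so that $W^{s,-}(\sigma)\subset F$ and $W^{s,+}(\sigma)\cap F=\emptyset$. We shall push the unstable manifold towards the positive side. After the pushing, negative orbits which start very close to $F$ are forced through the negative side, and so they stay close to $F$.

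In what follows $\tilde w=(\tilde\xi,\tilde z)$ refers to the unperturbed flow $X$. For small $\theta>0$ let $\phi:M\to[0,1]$ be a $C^\infty$ function such that
\begin{itemize}
\item $\phi$ is supported in the union, over the active singularities, of the sets $\{1/4<|u|<3/4,\ |\tilde w|<2\theta\}$;
\item $\phi=1$ on the corresponding sets $\{1/3\le|u|\le2/3,\ |\tilde w|\le\theta\}$.
\end{itemize}
We define
$$Z=\phi\,\partial_z,\qquad Y=X+\eps Z.$$
The singularities, their local stable manifolds and the points $p^\pm_e$ are the same for $X$ and $Y$.

\begin{lemma}\label{push}
There are $c,C_1>0$ and a neighborhood of each $S_\sigma$, all independent of $\theta$, such that the following holds when $\eps$ is small in terms of $\theta$. Let $\sigma$ be active and $|e|\le\eta$.
\begin{enumerate}
\item In the neighborhood of $S_\sigma$, the set $F$ does not meet $L^+_{X,e}$, and $h\ge c\eps$ on $L^+_{Y,e}\cup W^u_\loc(Y)$.
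\item For each $y\in L^-_{Y,e}\cup W^u_\loc(Y)$ with $|u|=1$ there is $x\in L^-_{X,e}\cup W^u_\loc(X)$ such that $d(x,y)\le C_1\eps$ and $\iota^-_{X,e}(x)=\iota^-_{Y,e}(y)$. The same holds with $X$ and $Y$ interchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the $2$-Lipschitz function $\ell=\tilde z-|\tilde\xi|$. Let $q\in F$ be near $S_\sigma$ and put $q'=\pi_{X,0}(q)\in F$. If $q'$ were in $L^+_{X,0}$, then $\iota^+(q')$ would be a point of $F$ near $p^+_0\notin F$. This is impossible in a small enough neighborhood of $S_\sigma$. Hence $\tilde z(q')\le-2|\tilde\xi(q')|$. As $q$ and $q'$ lie in one local leaf,
$$\tilde z(q)\le\tilde z(q')+|\tilde\xi(q)-\tilde\xi(q')|\le|\tilde\xi(q)|.$$
So $\ell\le0$ on $F$ near $S_\sigma$. Since $\ell>0$ on $L^+_{X,e}$, the first assertion follows.

Along the orbits of $Y$, equations (\ref{ode}) hold with the extra term $\eps\phi\ge0$ in $\dot{\tilde z}$. So $L^+_{Y,e}$ lies in the cone $\tilde z\ge2|\tilde\xi|$, where
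$$\dot{\tilde z}\ge-2a\tilde z+\eps\phi .$$
Take $y\in L^+_{Y,e}$ near $S_\sigma$. Its orbit segment in $L^+_{Y,e}$ has spent a bounded time in $|u|\ge1/3$. In such a time $\tilde z$ cannot fall from about $1$ to nearly $0$. Therefore the segment has crossed the whole shell $1/3\le|u|\le2/3$, which takes a time bounded below. Either $\phi=1$ during all this crossing, or $\tilde z\ge\theta/2\ge\eps$ at some moment of it. In both cases $\ell(y)\ge\tilde z(y)/2\ge2c\eps$, for some $c>0$ independent of $\theta$. Shrinking the neighborhood, we conclude that $h(y)\ge c\eps$. The inequality extends to $W^u_\loc(Y)$ by continuity.

(2) Follow $y$ backwards under $Y$ until it reaches $|u|=1/4$ or $D^-_e$. Then go forwards under $X$ for the same time, and call $x$ the resulting point. The two fields agree where $|u|\le1/4$, so $\iota^-_{X,e}(x)=\iota^-_{Y,e}(y)$. The time involved is bounded and $|Y-X|\le\eps$. Gronwall's inequality, with the Lipschitz constant of $X$, gives $d(x,y)\le C_1\eps$. The other direction is identical.
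\end{proof}

If no singularity is active we take $Z=0$ and $c=C_1=1$. Set
$$\delta=\frac{c\eps}{2C},\qquad \Delta=C\delta+C_1\eps .$$
We choose the remaining constants in the following order.
\begin{enumerate}
\item Take $\kappa$ with $3\kappa\Delta\le\delta/2$. This condition does not involve $\eps$ or $\theta$. Take $\beta$ from Lemma \ref{sheet}.
\item Take $T$ so large that, for all flows near $X$, exit points of passages longer than $T-T_0$ are very close to $S_\sigma$. More precisely, we require that they have $|\tilde z|<\beta/2$, that they lie in a compact part of the neighborhoods where $\pi$ is defined and Lemma \ref{push} applies, and that they stay a definite distance from $F$ if $F\cap S_\sigma=\emptyset$.
\item Take $\theta$ so small that every passage which meets the support of $Z$ lasts more than $T$. Then a segment of length at most $T$ with both ends in $N$ misses this support. So it is an orbit segment of $X$ if and only if it is one of $Y$.
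\item Take $\eps$ small in terms of all the above.
\end{enumerate}
Note that $F\cap S_\sigma\ne\emptyset$ implies that $\sigma$ is full or active.

\begin{lemma}\label{back}
Let $y\in N\cap\Lambda(Y)$ satisfy $h(y)\le\delta$. Then either $y\in W^u_Y(\sigma)$ for a full singularity $\sigma$, or $y^-$ is defined and $h(y^-)\le\delta/2$.
\end{lemma}

\begin{proof}
The maps $g$ given by Lemma \ref{regular} for $X$ send points of $F$ to points of $F$. A short step is an orbit segment of $X$, so in that case $h(y^-)\le Ce^{-\lambda T_0}\delta\le\delta/2$.

In a long step the same argument gives $h(y')\le C\delta=c\eps/2$ at the exit point $y'$. So the corresponding singularity $\sigma$ is full or active. If it is full, then $X=Y$ on $\widehat Q_\sigma$. We may assume $y'\notin W^u_\loc$ and, by symmetry, $y'\in L^-_{X,e}$; we put $x'=y'$. If $\sigma$ is active, then $y'\in L^-_{Y,e}$ for some $e$ by Lemma \ref{push}(1), and we take $x'$ from Lemma \ref{push}(2). In both cases
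$$\iota^-_{X,e}(x')=y^-,\qquad h(x')\le\Delta,\qquad p^-_e\in F.$$
Join $x'$ to $F$ by a straight segment of length at most $\Delta$ and project it by $\pi_{X,e}$. By (\ref{proj}) we obtain a path in $L_{X,e}\cap B(x',3\Delta)$ from $x'$ to a point of $F$. Its first point $q$ in $F\cup W^u_\loc(X)$ belongs to $L^-_{X,e}\cup W^u_\loc(X)$, and $\iota^-_{X,e}(q)\in F$. By Lemma \ref{sheet}, $h(y^-)\le3\kappa\Delta\le\delta/2$.
\end{proof}

Next we check that the pushing has not moved all of $\Lambda(Y)$ away from $F$. This is where (B2) is needed.

\begin{lemma}\label{survive}
If no singularity is full, there is $y\in\Lambda(Y)\setminus Q$ with $h(y)<\delta$.
\end{lemma}

\begin{proof}
The symbols $O(\eps)$ and $o(\eps)$ refer to $\eps\to0$ with $\theta$ fixed, and are uniform in the points involved. We start with a remark. If $q\in U$, $h(q)=O(\eps)$ and $q'\in W^{ss}_Y(q)$ is at leaf distance $O(\eps)$ from $q$, then
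\begin{equation}\label{slide}
h(q')\le h(q)+o(\eps).
\end{equation}
Indeed, consider the $Y$-leaf of $q$ and the $X$-leaf of a point of $F$ nearest to $q$. In a ball of radius $O(\eps)$ both are graphs of slope $o(1)$ over $E^s_X(q)$, and the second one is contained in $F$.

By (B2), $F$ contains a chain transitive set $R$ of $X$ which is not a singularity. Being compact and invariant, $R$ lies in $\Lambda$. For $x\in R\cap N$ let $x^-\in R\cap N$ be defined by the flow $X$. If the step from $x$ is long, its singularity $\sigma$ is active. By Lemma \ref{push}(1) its exit point $x'$ lies in some $L^-_{X,e}$ or in $W^u_\loc(X)$. In the latter case $\sigma\in R$, so $R$ contains a regular orbit of $W^s(\sigma)$. This orbit lies in $F$, so it enters $Q_\sigma$ for the last time at some $p^-_e$. We then define $x^-=p^-_e$. With this convention $x^-$ is always defined, and $x^-=\iota^-_{X,e}(x')$ in every long step.

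We claim that if $x\in R\cap N$ and $d(y,x)\le\delta$, there are $\hat y\in B(x^-,\delta)$ and $t\ge1$ such that $Y_t(\hat y)\in W^{ss}_Y(y)$, at leaf distance $O(\eps)$ from $y$.

For a short step this is Lemma \ref{regular} applied to $Y$. For a long step, that lemma gives $q\in B(x',C\delta)$ and $s\in(-1,T_0+1)$ such that $Y_s(q)\in W^{ss}_Y(y)$, at leaf distance $O(\eps)$ from $y$. Lemma \ref{push}(2) gives $y'\in L^-_{Y,e}\cup W^u_\loc(Y)$ with $\iota^-_{Y,e}(y')=x^-$ and $d(y',q)\le\Delta$. The point $q'=\pi_{Y,e}(q)$ is within $3\Delta$ of $y'$, and at leaf distance at most $2\Delta$ from $q$. Since $x'\in F$, (\ref{slide}) gives
$$h(q')\le C\delta+o(\eps)<c\eps.$$
By Lemma \ref{push}(1), $q'\in L^-_{Y,e}$. So $q'$ lies on the positive orbit of $\hat y=\iota^-_{Y,e}(q')$, and is reached after a long time. Lemma \ref{sheet} for $Y$ gives $d(\hat y,x^-)\le3\kappa\Delta\le\delta$. The claim follows.

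Fix $x_0\in R\setminus Q$, independently of $\eps$, and put $x_{n+1}=x_n^-$. Starting from $y_0=x_0$, the claim yields points $y_n\in B(x_n,\delta)\subset U$ and times $s_n\ge n$ with $Y_{s_n}(y_n)\in W^{ss}_Y(x_0)$. Leaves are contracted exponentially, so the successive errors are bounded by a geometric series. Hence the leaf distance from $Y_{s_n}(y_n)$ to $x_0$ is $O(\eps)$, uniformly in $n$. Any accumulation point $y$ of this sequence belongs to $\Lambda(Y)$. For $\eps$ small it lies outside $Q$, and $h(y)=o(\eps)<\delta$ by (\ref{slide}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nec}]
By Proposition \ref{dense}(1) there is a periodic orbit $\gamma\subset\Lambda$ disjoint from $F$. For $\eps$ small, $h>\delta$ on $\gamma_Y$.

Around each full singularity $\sigma$ choose a small open ball $V_\sigma$ whose closure misses $\gamma_Y$. Since $W^s(\sigma)\subset F$, we can arrange that each point of $Cl(V_\sigma)\cap\Lambda(Y)$ either lies in $W^u_\loc(Y)$, or entered $Q_\sigma$ more than two time units earlier at a point where $h\le\delta/2$. Define
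$$O=\{y\in\Lambda(Y)\setminus Q:\ h(y)<\delta\}\ \cup\bigcup_{\sigma\ \mathrm{full}}(V_\sigma\cap\Lambda(Y)).$$
This set is open in $\Lambda(Y)$ and its closure misses $\gamma_Y$. It is nonempty: this is clear if there is a full singularity, and otherwise it is Lemma \ref{survive}.

A point of $N\cap\Lambda(Y)$ with $h\le\delta/2$ has points of $O$ arbitrarily near it on its orbit, because the flow is transverse to the faces of $Q$. By Lemma \ref{back} and the choice of the $V_\sigma$, every $y\in Cl(O)$ therefore satisfies $Y_{-t}(y)\in O$ for some $t\ge1$. By compactness there are $\tau\ge1$ and a compact set $O'\subset O$ such that one can always take $t\in[1,\tau]$ and $Y_{-t}(y)\in O'$.

Consequently, a pseudo-orbit of the reversed flow in $\Lambda(Y)$ which starts in $O$ and has small enough jumps returns to $O$ at time intervals between $1$ and $\tau$. So it remains in an arbitrarily small neighborhood of the compact set $Y_{[-\tau,0]}(Cl(O))$. This set is disjoint from $\gamma_Y\subset\Lambda(Y)$. Hence $\Lambda(Y)$ is not chain transitive.
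\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
By the Birkhoff--Smale theorem a homoclinic class is transitive and has dense periodic orbits. So (c) implies (a) and (b). Each of these implies (d), since transitive sets and sets with dense closed orbits are chain recurrent. Theorem \ref{suff} says that (e) implies (c).

Finally, assume (d). The sets $\Lambda(Y)$ are connected and attracting, so they are chain transitive whenever they are chain recurrent. Taking $Z=0$ and applying Lemma \ref{basic}, we see that the singularities of $\Lambda$ are Lorenz-like. By Theorem \ref{nec} there is no barrier. Thus (e) holds.
\end{proof}

\section{Proof of Theorem \ref{thB}}

In this section $\Lambda$ is transitive and $\dim E^c=2$. Its singularities are Lorenz-like by Lemma \ref{basic}. For $y$ near $N$, the flow sweeps the local leaf of $y$ into a $C^1$ hypersurface of uniform size, which we call the {\em plaque} of $y$. Locally the plaques form a topological foliation of codimension one. Note also that $D^\pm_e$ is now an interval transverse to the plaques, and that $L$ is a surface.

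\begin{lemma}\label{finite}
Let $F\subsetneq\cB$ be closed, invariant and saturated. Then the positive orbit of every point of $F\cap\Lambda$ converges to a closed orbit.
\end{lemma}

\begin{proof}
Say that $y\in N$ is {\em $\rho$-pinched} if $F\cap B(y,\rho)$ contains two points which are strictly separated by the plaque of $y$. We first show that, for $\rho$ small, if $y\in N\cap\Lambda$ is $\rho$-pinched and $y^-$ is defined, then $y^-$ is $\rho$-pinched.

Take $\beta$ from Lemma \ref{sheet} for $\kappa=1/(3C)$. Take $T$ so large that exit points of long steps have $|\tilde z|<\beta/2$ and lie well inside the domain of $\pi$. In the proof of Lemma \ref{regular} the parameter $v$ is now real, and its sign tells on which side of the plaque $q$ lies. So $g$ preserves separation by plaques. This settles short steps. It also shows that in a long step the exit point $y'$, say in $L^-_{X,e}$, is $C\rho$-pinched.

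Projecting by $\pi$, we obtain $q_1,q_2\in F\cap L\cap B(y',3C\rho)$ on opposite sides of the orbit of $y'$ in the surface $L$. Let $q_1$ be the one on the side away from $W^u_\loc$. Then $q_1\in L^-$. The point $\iota^-(q_1)$ belongs to $F\cap B(y^-,\rho)$, and $y^-$ lies strictly between it and $p^-_e$ in the interval $D^-_e$. If $q_2\in L^-$, then $\iota^-(q_2)\in F\cap B(y^-,\rho)$ lies on the other side of $y^-$, and we are done. If not, then $B(y',3C\rho)$ meets $W^u_\loc$, as one sees by projecting a straight segment as in Lemma \ref{back}. So $d(y^-,p^-_e)\le\rho$ and $d(p^-_e,F)\le2\rho$. The compact set $\{p^-_e:|e|\le\eta\}$ lies in one side, so it is either contained in $F$ or at positive distance from $F$. For $\rho$ small we get $p^-_e\in F$, and again $y^-$ is $\rho$-pinched.

Now suppose that the orbit of $x\in F\cap\Lambda$ does not converge to a closed orbit. Then it accumulates on a point $x_*\in\Lambda\setminus Q$. Its successive returns near $x_*$ lie in different plaques. Otherwise $X_t(x)\in W^{ss}(x)$ for some $t>0$, and the orbit would converge to a closed one. So there are returns $x_n\to x_*$ whose plaques are strictly monotone. For any $\rho>0$ and $n$ large, the points $x_{n-1}$ and $x_{n+1}$ show that every point near $x_n$ is $\rho$-pinched.

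By transitivity one of these pinched points $y\in\Lambda$ has $\alpha$-limit set $\Lambda$. For $\rho$ small, all the points $y,y^-,(y^-)^-,\dots$ are then defined and $\rho$-pinched, so they lie within $\rho$ of $F$. By Proposition \ref{dense}(1) there is a periodic orbit $\gamma\subset\Lambda$ disjoint from $F$. The negative orbit of $y$ follows $\gamma$ arbitrarily closely for arbitrarily long times, and $\gamma\not\subset Q$. So the above sequence accumulates on $\gamma$. This is a contradiction when $\rho<d(\gamma,F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Let $F$ be a barrier. Suppose that it contains neither a periodic orbit nor the stable manifold of a singularity. By (B2) it contains a chain transitive set $R$ which is not a singularity. By Lemma \ref{finite} every orbit of $R$ converges to a singularity of $R$. Each such singularity has an unstable separatrix in $R$. There are finitely many singularities, so these separatrices contain a cycle, possibly a homoclinic loop. This proves (1).

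Since $\Lambda$ is chain transitive, Theorem \ref{nec} shows that some singularity is active. Thus $F$ contains one of its unstable separatrices, which converges to a closed orbit by Lemma \ref{finite}. This proves (2). The last assertion follows from (2) and Theorem \ref{thA}.
\end{proof}

\begin{thebibliography}{ABMR}

\bibitem[Ar]{Ar} V. Ara\'ujo, Finitely many physical measures for sectional-hyperbolic attracting sets and statistical stability, {\em Ergodic Theory Dynam. Systems} 41 (2021), 2706--2733.

\bibitem[AM]{AM} V. Ara\'ujo, I. Melbourne, Existence and smoothness of the stable foliation for sectional hyperbolic attractors, {\em Bull. London Math. Soc.} 49 (2017), 351--367.

\bibitem[ABMR]{ABMR} A. Arbieto, W. Britto, C. A. Morales, E. Rego, Robust transitivity without sectional-hyperbolicity, arXiv:2603.16476.

\bibitem[AP]{AP} A. Arroyo, E. R. Pujals, Dynamical properties of singular-hyperbolic attractors, {\em Discrete Contin. Dyn. Syst.} 19 (2007), 67--87.

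\bibitem[BBP]{BBP} D. Barros, C. Bonatti, M. J. Pacifico, Upper, down, two-sided Lorenz attractor, collisions, merging and switching, arXiv:2101.07391.

\bibitem[C]{C} C. Conley, {\em Isolated invariant sets and the Morse index}, CBMS Regional Conference Series in Mathematics 38, Amer. Math. Soc., 1978.

\bibitem[CY]{CY} S. Crovisier, D. Yang, Robust transitivity of singular hyperbolic attractors, {\em Math. Z.} 298 (2021), 469--488.

\bibitem[GW]{GW} J. Guckenheimer, R. F. Williams, Structural stability of Lorenz attractors, {\em Publ. Math. IH\'ES} 50 (1979), 59--72.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, {\em Invariant manifolds}, Lecture Notes in Mathematics 583, Springer, 1977.

\bibitem[MM]{MM} R. Metzger, C. A. Morales, Sectional-hyperbolic systems, {\em Ergodic Theory Dynam. Systems} 28 (2008), 1587--1597.

\bibitem[MP]{MP} C. A. Morales, M. J. Pacifico, Sufficient conditions for robustness of attractors, {\em Pacific J. Math.} 216 (2004), 327--342.

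\bibitem[MPP]{MPP} C. A. Morales, M. J. Pacifico, E. R. Pujals, Robust transitive singular sets for 3-flows are partially hyperbolic attractors or repellers, {\em Ann. of Math.} 160 (2004), 375--432.

\bibitem[MPu]{MPu} C. A. Morales, E. R. Pujals, Singular strange attractors on the boundary of Morse--Smale systems, {\em Ann. Sci. \'Ecole Norm. Sup.} 30 (1997), 693--717.

\bibitem[RV]{RV} E. Rego, K. J. Vivas, A trichotomy for generic sectional-hyperbolic chain-recurrent classes, arXiv:2601.01318.

\end{thebibliography}

\end{document}
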